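\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\title{Interior points and densities of images under Gaussian processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\sf E}}
\renewcommand{\P}{{\sf P}}
\newcommand{\M}{{\cal M}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\Hh}{{\cal H}}
\newcommand{\Le}{{\cal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{{\rm diam}\,}
\newcommand{\spt}{{\rm spt}\,}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{$\Box$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
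\maketitle

\begin{abstract}
\noindent Let $X:\R^N\to\R^d$ belong to a class of Gaussian fields, including fractional Brownian motion, with increments of size $\sigma(r)$ at distance $r$. Let $\mu$ give mass comparable to $h(r)$ to the balls of radius $r$ centred in its compact support $E$, where $h/\sigma^d$ is monotonic. We show that $X(E)$ has interior points, and that the image of $\mu$ has a continuous density, precisely when
$$\int_0^1\Big(\frac{h(r)}{\sigma(r)^d}\Big)^{1/2}\frac{dr}{r}<\infty .$$
This yields the sharp Hausdorff measure and capacity tests for interior points, Brownian images that have positive measure but are nowhere dense, and a necessary and sufficient condition for joint continuity of local times. For arbitrary compact sets we show that no criterion for interior points can be invariant under bi-Lipschitz maps, even for Brownian motion.
\end{abstract}

\section{Introduction}

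There are three classical questions about the image of a compact set $E\subseteq\R^N$ under a random process $X:\R^N\to\R^d$: what is its dimension, when has it positive Lebesgue measure, and when has it interior points? For index-$\alpha$ fractional Brownian motion the first is answered by the formula
$$\dim_{\rm H}X(E)=\min\Big\{d,\frac{\dim_{\rm H}E}{\alpha}\Big\}\quad\mbox{a.s.},$$
see Kahane \cite{Kah}. For Brownian motion $B$ on the line the second was settled by Hawkes \cite{Haw}:
$$\P\{\Le(B(E))>0\}>0\quad\mbox{if and only if}\quad{\rm Cap}_{1/2}E>0,$$
where $\Le$ is Lebesgue measure and ${\rm Cap}_{1/2}$ is Riesz capacity.

Work on the third question began with Kaufman \cite{Kau}, who proved that $B(E)$ has interior points if $\dim_{\rm H}E>\frac12$. There are extensions to fractional Brownian motion by Pitt \cite{Pitt} and Kahane \cite{Kah}, to Gaussian fields with stationary increments by Shieh and Xiao \cite{SX}, to the Brownian sheet by Khoshnevisan and Xiao \cite{KX}, and to fractional Brownian motion with drift by Erraoui and Hakiki \cite{EH}. All of these give sufficient conditions. As far as we know, it has not been determined, even for Brownian motion, where the threshold for interior points lies, or whether it differs from the threshold for positive measure.

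There are parallel questions for the image $\mu_X=\mu\circ X^{-1}$ of a measure $\mu$. Falconer and Xiao \cite{FX} found its generalized dimensions,
$$D_q(\mu_X)=\min\Big\{d,\frac1\alpha D_q(\mu)\Big\}\quad\mbox{a.s.}\qquad(q>1).$$
Once these reach $d$ they carry no more information, and one wants to know whether $\mu_X$ has a bounded or continuous density. When $\mu$ is Lebesgue measure this density is the local time. Local nondeterminism was developed by Berman \cite{Be}, Pitt \cite{Pitt} and Cuzick and DuPreez \cite{CD} to give sufficient conditions for its continuity. Converse results are known for L\'evy processes: see Barlow \cite{Bar} for the exact condition for continuity of local time, and Kesten \cite{Kes} for processes with nowhere dense range. These rest on the Markov property.

Our main result is an integral test that answers the question for sets and the question for measures together. Suppose, for example, that $X$ is index-$\alpha$ fractional Brownian motion, that $\mu(B(t,r))\asymp h(r)$ for $t$ in the support $E$ of $\mu$, and that $h(r)/r^{\alpha d}$ is monotonic. If
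\be
\int_0^1\Big(\frac{h(r)}{r^{\alpha d}}\Big)^{1/2}\frac{dr}{r}\label{introtest}
\ee
converges then $\mu_X$ has a continuous density and $X(E)$ is the closure of its interior. If it diverges then $\mu_X$ has no bounded density and $X(E)$ is nowhere dense. The usual energy condition for positive measure is the convergence of (\ref{introtest}) without the square root, so the two thresholds differ. Each half of the test comes from a theorem valid for arbitrary sets or measures. Some regularity is needed for the halves to meet: we construct two bi-Lipschitz equivalent sets of which only one has a Brownian image with interior points.

The square root has a simple explanation. About $Z=r^{\alpha d}/h(r)$ of the cubes of side $r$ that meet $E$ are mapped close to a typical point $z$ of the image. They move almost independently, so by displacing $z$ a distance $r^{\alpha}$ one can alter this population by a proportion $Z^{-1/2}$, and (\ref{introtest}) adds up these proportions over all scales. The main difficulty is in the divergent case. A point that is displaced again and again is no longer typical, and to find a hole in $X(E)$ the population must be brought exactly to zero. We deal with both problems by choosing $z$, at each scale, to minimize a weighted forecast of all the future populations. The cube root of this forecast falls on average by a definite amount at every step for which $z$ is still covered.

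In Section 3 we extract from $X$ a series of bumps with independent coefficients. Section 4 contains upper and lower estimates for the fluctuations that these produce, and Section 5 contains two covering estimates for the bi-Lipschitz example. The theorems are proved in Section 6.

\section{Main definitions and results}

We write $|\cdot|$ for the maximum norm and $B(t,r)$ for the corresponding closed ball. Throughout, $E\subseteq\R^N$ is a non-empty compact set, $N_r(E)$ is the number of half-open $r$-mesh cubes that meet $E$, and $\mu$ is a Borel probability measure on $\R^N$ with compact support $\spt\mu$. The letters $c,C$ denote positive constants that may change from line to line.

Let $\sigma$ be an increasing homeomorphism of $[0,1]$, extended by $\sigma(r)=1$ for $r>1$, such that for some $0<\alpha_1\le\alpha_2<1$
\be
c\,(r/s)^{\alpha_2}\le\frac{\sigma(r)}{\sigma(s)}\le C\,(r/s)^{\alpha_1},\qquad 0<r\le s\le1,\label{scaling}
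\ee
and put
$$f_\sigma(\lambda)=(1+|\lambda|)^{-N}\sigma\big((1+|\lambda|)^{-1}\big)^2,\qquad\lambda\in\R^N .$$
The coordinates of $X:\R^N\to\R^d$ will be independent copies of a continuous centred Gaussian field $X_0$ that satisfies the following Condition {\bf (S)}:
\begin{itemize}
\item[{\bf (S1)}] $\E\big[(X_0(s)-X_0(t))^2\big]\le C\sigma(|s-t|)^2$ whenever $|s-t|\le1$.
\item[{\bf (S2)}] For all $t_1,\ldots,t_m\in\R^N$ and all real $a_1,\ldots,a_m$ with sum zero,
$${\rm Var}\Big(\sum_k a_kX_0(t_k)\Big)\ge c\int_{\R^N}\Big|\sum_k a_ke^{i\langle\lambda,t_k\rangle}\Big|^2f_\sigma(\lambda)\,d\lambda .$$
\end{itemize}
Condition {\bf (S2)} is a spectral form of strong local nondeterminism. It holds whenever $X_0$ has stationary increments and a spectral density at least $cf_\sigma$. Thus {\bf (S)} holds with $\sigma(r)=r^\alpha$ for index-$\alpha$ fractional Brownian motion, and for the fractional Riesz-Bessel motions considered in \cite{FX} with $\alpha=\gamma+\beta-N/2\in(0,1)$. For every $\sigma$ satisfying (\ref{scaling}) it holds for the fields with spectral density comparable to $f_\sigma$.

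A non-decreasing function $w:(0,\infty)\to(0,\infty)$ is a {\it Dini function} if $\int_0^1w(r)\,dr/r<\infty$. For any non-decreasing positive $w$ define the kernel
$$K_w(r)=\frac1{\sigma(r)^d\,w(r)},\qquad K_w(0)=\infty .$$
The set $E$ has {\it positive $K_w$-capacity} if $\iint K_w(|s-t|)\,d\mu(s)d\mu(t)<\infty$ for some $\mu$ supported by $E$.

Our first theorem makes no regularity assumption on $E$ or $\mu$.

\begin{theo}\label{main}
Let $X$ satisfy Condition {\bf (S)}.
\begin{itemize}
\item[(i)] Let $w$ be a Dini function. If
\be
\sup_{t\in\spt\mu}\int K_w(|s-t|)\,d\mu(s)<\infty,\label{pot}
\ee
then almost surely $\mu_X$ has a continuous density. If $E$ has positive $K_w$-capacity, then almost surely $X(E)$ has interior points.
\item[(ii)] If
\be
\int_0^1\Big(\frac1{N_r(E)\,\sigma(r)^d}\Big)^{1/2}\frac{dr}r=\infty,\label{cover}
\ee
then almost surely $X(E)$ is nowhere dense.
\item[(iii)] If, for a set of $t$ of positive $\mu$-measure,
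\be
\int_0^1\Big(\frac{\mu(B(t,r))}{\sigma(r)^d}\Big)^{1/2}\frac{dr}r=\infty,\label{wolff}
\ee
then almost surely $\mu_X$ does not have a bounded density.
\end{itemize}
\end{theo}

Call $\mu$ {\it $h$-regular} if $c\,h(r)\le\mu(B(t,r))\le C\,h(r)$ for all $t\in\spt\mu$ and $0<r\le1$. For such measures the three parts combine to give a dichotomy.

\begin{theo}\label{dich}
Let $X$ satisfy Condition {\bf (S)}. Let $\mu$ be $h$-regular with support $E$, where $h(r)/\sigma(r)^d$ is monotonic near $0$, and let
$$J=\int_0^1\Big(\frac{h(r)}{\sigma(r)^d}\Big)^{1/2}\frac{dr}r .$$
\begin{itemize}
\item[(i)] If $J<\infty$ then, almost surely, $\mu_X$ has a continuous density and $X(E)$ is the closure of its interior.
\item[(ii)] If $J=\infty$ then, almost surely, $X(E)$ is nowhere dense and there is no open set meeting $X(E)$ on which $\mu_X$ has a bounded density.
\end{itemize}
\end{theo}

This identifies the Hausdorff measures ${\cal H}^h$ and the capacities whose positivity forces interior points.

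\begin{cor}[Fractional Brownian motion]\label{fbm}
Let $X$ be index-$\alpha$ fractional Brownian motion with $\alpha d<N$. Let $w$ be positive and non-decreasing with $w(2r)/w(r)\to1$ as $r\to0$, and put
$$h(r)=r^{\alpha d}w(r)^2,\qquad K_w(r)=r^{-\alpha d}w(r)^{-1}\qquad(0<r\le1).$$
\begin{itemize}
\item[(i)] If $w$ is a Dini function, and $E$ has positive ${\cal H}^h$-measure or positive $K_w$-capacity, then almost surely $X(E)$ has interior points.
\item[(ii)] Otherwise there is a compact set $E$ of positive ${\cal H}^h$-measure and positive $K_w$-capacity such that, almost surely, $X(E)$ has positive Lebesgue measure and is nowhere dense.
\end{itemize}
\end{cor}

Thus the gauge $r^{\alpha d}(\log\frac1r)^{-a}$ guarantees interior points exactly when $a>2$, and the kernel $r^{-\alpha d}\log\frac1r\,(\log\log\frac1r)^a$ does so exactly when $a>1$. In particular, Hawkes's condition ${\rm Cap}_{1/2}E>0$ does not imply that $B(E)$ has interior points.

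The {\it local time} $L(z,u)$, where $z\in\R^d$ and $u\in[0,1]^N$, is the density at $z$ of the image under $X$ of Lebesgue measure on $[0,u]=\prod_j[0,u_j]$.

\begin{cor}[Local times]\label{lt}
Let $X$ satisfy Condition {\bf (S)}, with $r^N/\sigma(r)^d$ monotonic near $0$. If
$$\int_0^1\frac{r^{N/2-1}}{\sigma(r)^{d/2}}\,dr<\infty$$
then almost surely $X$ has a jointly continuous local time and $X([0,1]^N)$ is the closure of its interior. Otherwise, almost surely, $X$ has no bounded local time and $X([0,1]^N)$ is nowhere dense.
\end{cor}

For example, let $N<d$ and $\sigma(r)\asymp r^{N/d}(\log\frac1r)^\gamma$ near $0$. Hakiki, Lee and Xiao \cite{HLX} recently showed that fields of this type with stationary increments hit points if and only if $\gamma>1/d$, which is also the condition for a square integrable local time. By Corollary \ref{lt}, the local time is continuous, and the range contains a ball, if and only if $\gamma>2/d$.

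One might hope to close the gap between parts (i) and (ii) of Theorem \ref{main} by a criterion like that of Hawkes, valid for all compact sets. Our last theorem shows that this cannot be done.

\begin{theo}\label{bilip}
Let $B$ be Brownian motion on the line. There are a compact set $E\subseteq[0,1]$ and an increasing bi-Lipschitz homeomorphism $\Psi$ of $[0,1]$ such that, almost surely, $B(E)$ has interior points and $B(\Psi(E))$ is nowhere dense.
\end{theo}

So the sets whose Brownian images have interior points are not characterized by a Hausdorff measure, packing measure or capacity with doubling gauge or kernel, or by any combination of these.

\section{Decomposition of the field}

In this section we first write $X$ as the sum of a series of bumps and an independent remainder. We then condition on most of the randomness, leaving only small perturbations governed by independent signs.

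Fix $b=100$. For $n\ge0$ let $\delta_n=b^{-n}$, define $r_n\in(0,1]$ by $\sigma(r_n)=\delta_n$, and let $\M_n$ be the family of $r_n$-mesh cubes. By (\ref{scaling}),
\be
c\,b^{-i/\alpha_1}\le r_{n+i}/r_n\le C\,b^{-i/\alpha_2}.\label{rn}
\ee
Fix a smooth $\varphi:\R^N\to[0,1]$, equal to $1$ on $[0,1]^N$, with compact support in $(-1,2)^N$. For $Q=r_n(j+[0,1)^N)\in\M_n$ let $\varphi_Q(t)=\varphi(t/r_n-j)$. Then $\varphi_Q=1$ on $Q$, and $\varphi_Q$ is supported in the interior of the concentric cube $3Q$. Let $\xi_Q$ be independent standard Gaussian vectors in $\R^d$ and, for $\kappa>0$, put
$$W=\kappa\sum_{n\ge0}\delta_n\sum_{Q\in\M_n}\xi_Q\varphi_Q .$$
Only exponentially many cubes of $\M_n$ meet a given bounded set, so almost surely the series converges locally uniformly.

\begin{lem}\label{split}
If $\kappa$ is small enough, there is a continuous Gaussian field $Y$, independent of $W$, such that the increments of $Y+W$ have the same joint law as those of $X$.
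\end{lem}

\pf
We may take $d=1$. Let $\nu$ be a finitely supported signed measure of total mass zero, let $\hat\nu(\lambda)=\int e^{i\langle\lambda,t\rangle}d\nu(t)$, and write $\varphi(x)=\int\phi(\lambda)e^{i\langle\lambda,x\rangle}d\lambda$ with $\phi$ a Schwartz function. Up to a constant factor, the numbers $\int\varphi_Q\,d\nu$ for $Q\in\M_n$ are the Fourier coefficients of the $2\pi$-periodization of $\phi(\lambda)\hat\nu(\lambda/r_n)$. The periodization of $|\phi|$ is bounded, so Parseval's identity and the Cauchy-Schwarz inequality give
$$\sum_{Q\in\M_n}\Big(\int\varphi_Q\,d\nu\Big)^2\le Cr_n^N\int|\hat\nu(\lambda)|^2(1+r_n|\lambda|)^{-N-2}\,d\lambda .$$
Put $s=(1+|\lambda|)^{-1}$. Since $1+r_n|\lambda|\ge\max\{1,r_n/s\}$, it follows from (\ref{scaling}) that
\begin{align*}
\sum_n\delta_n^2r_n^N(1+r_n|\lambda|)^{-N-2}
&\le s^N\sum_{r_n\le s}\delta_n^2+Cs^N\sigma(s)^2\sum_{r_n>s}\Big(\frac{\sigma(s)}{\delta_n}\Big)^{2/\alpha_2-2}\\
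&\le Cf_\sigma(\lambda).
\end{align*}
By {\bf (S2)}, ${\rm Var}\int W\,d\nu\le{\rm Var}\int X\,d\nu$ for all such $\nu$ if $\kappa$ is small. Hence the covariance of $X-X(0)$ minus that of $W-W(0)$ is non-negative definite. Let $Y$ be an independent centred Gaussian field with this covariance. It satisfies {\bf (S1)}, so it has a continuous version.
\qed

None of our conclusions is affected by adding a random constant to $X$. We therefore assume from now on that $X=Y+W$. In the next lemma $e_1$ is the first coordinate vector of $\R^d$, and the index pairs $(n,Q)$ run over $n\ge0$ and $Q\in\M_{n+i}$, $i\ge0$.

\begin{lem}\label{signs}
On a suitable probability space there are a $\sigma$-field $\G$, a $\G$-measurable continuous function $f$, $\G$-measurable numbers $\tau_{n,Q}$, and independent uniform signs $\eps_{n,Q}$, independent of $\G$, such that
\be
X=f+e_1\sum_{n\ge0}V_n,\qquad V_n=\delta_n\sum_{i\ge0}\sum_{Q\in\M_{n+i}}\tau_{n,Q}\,\eps_{n,Q}\,\varphi_Q,\label{signrep}
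\ee
where $0<\tau_{n,Q}\le\kappa b^{-i}$ and $\E\,\tau_{n,Q}^{-4}\le C^{i+1}$. If $\kappa$ is small enough then, for every choice of the signs,
\be
\sum_{j\ge n}\|V_j\|_\infty\le\frac{\delta_n}{100},\qquad\diam(X-f)(3Q)\le\frac{\delta_l}{100}\quad(Q\in\M_l).\label{small}
\ee
\end{lem}

\pf
Let $\zeta$ be a standard normal variable and $F_k$ its conditional distribution function given $\lfloor\zeta\rfloor=k$. Given this event, $F_k(\zeta)=U+(1+\eps)/4$, where $U$ is uniform on $[0,\frac12)$ and $\eps$ is an independent uniform sign. Denote $F_k^{-1}(U)$ and $F_k^{-1}(U+\frac12)$ by $\bar\zeta-a$ and $\bar\zeta+a$. Then $\zeta=\bar\zeta+a\eps$, with $\eps$ independent of $(\bar\zeta,a)$. As $F_k'\le C(1+|k|)$, we have $c/(1+|k|)\le a\le\frac12$, so $\E a^{-4}<\infty$.

For $Q\in\M_l$, realize the first coordinate of $\xi_Q$ as $\sum_{i\ge0}2^{-(i+1)/2}\zeta_{Q,i}$ with independent standard normal $\zeta_{Q,i}$. For $0\le i\le l$ decompose $\zeta_{Q,i}=\bar\zeta+a\eps$ as above, and put
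$$\eps_{l-i,Q}=\eps,\qquad\tau_{l-i,Q}=\kappa b^{-i}2^{-(i+1)/2}a .$$
Let $\G$ be generated by $Y$, the other coordinates of the $\xi_Q$, the pairs $(\bar\zeta,a)$ and the remaining $\zeta_{Q,i}$. This gives (\ref{signrep}) and the bounds on $\tau_{n,Q}$. At most $3^N$ bumps of each size are non-zero at a point, so $\|V_j\|_\infty\le C\kappa\delta_j$. Similarly, for $Q\in\M_l$,
$$\diam(X-f)(3Q)\le C\kappa\sum_j\delta_j\min\{1,r_l/r_j\}\le C\kappa\delta_l,$$
by (\ref{rn}) and because $\alpha_2<1$. The constants in these two bounds do not depend on $\kappa$.
\qed

We fix such a $\kappa<\frac12$. The function $f$ may oscillate unusually fast on some cubes, so we cover $E$ by cubes adapted to $f$. Call $Q\in\M_{n+i}$ {\it $n$-small} if $\diam f(3Q)\le\delta_n/20$. For $t\in E$ let $Q_n(t)$ be the $n$-small cube containing $t$ with $i\ge0$ least. The family $\Cc_n=\{Q_n(t):t\in E\}$ is finite, since $f$ is locally uniformly continuous. For $Q\in\Cc_n\cap\M_{n+i}$ define, suppressing the dependence on $n$,
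$$E_Q=\{t\in E:Q_n(t)=Q\},\qquad\omega_Q=4^i\,\tau_{n,Q}^{-2}\ge4^i,$$
and choose a point $t_Q\in E_Q$. All of these depend only on $\G$, and the sets $E_Q$ partition $E$. Write $X^n=f+e_1\sum_{j<n}V_j$. By (\ref{small}), for every choice of the signs,
\be
|X(t)-X^n(t_Q)|\le\delta_n/10\qquad(Q\in\Cc_n,\ t\in3Q).\label{loc}
\ee

\begin{lem}\label{weight}
We have $\E\sum_{Q\in\Cc_n}\omega_Q\le CN_{r_n}(E)$, where $C$ does not depend on $n$ or $E$.
\end{lem}

\pf
Let $Q\in\M_{n+i}$. By {\bf (S1)}, (\ref{scaling}) and Kolmogorov's continuity estimate, each moment of $\delta_{n+i}^{-1}\diam X(3Q)$ is bounded uniformly in $Q$. By (\ref{small}) the same is true with $f$ in place of $X$. So, for every $p$, the probability that $Q$ is not $n$-small is at most $C_pb^{-ip}$. If $i\ge1$ and $Q\in\Cc_n$, then one of the at most $2^N$ cubes of $\M_{n+i-1}$ that meet $Q$ is not $n$-small. Thus $\P\{Q\in\Cc_n\}\le C_pb^{-ip}$, and the Cauchy-Schwarz inequality gives
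$$\E\big[\omega_Q;\,Q\in\Cc_n\big]\le C_pC^ib^{-ip/2}.$$
By (\ref{rn}), at most $C^iN_{r_n}(E)$ cubes of $\M_{n+i}$ meet $E$. Since $C$ does not depend on $p$, we may take $p$ large and sum over $i$.
\qed

We will combine this with an elementary observation.

\begin{lem}\label{div}
Let $x_n\ge0$ be numbers with $\sum x_n=\infty$, and let $\beta_n\ge0$ be random variables with $\P\{\beta_n<x_n\}\le\epsilon$ for all $n$. Then $\P\{\sum\beta_n<\infty\}\le\epsilon$.
\end{lem}

\pf
If $A=\{\sum\beta_n\le M\}$ had probability greater than $\epsilon$, then $M\ge\sum\E[\beta_n;A]\ge(\P(A)-\epsilon)\sum x_n=\infty$.
\qed

\section{Fluctuation estimates}

We begin with the upper estimate. Let $\F_n$ be generated by $Y$ and the $\xi_Q$ with $Q\in\M_j$, $j<n$. Given $\F_n$, the vector $X(t)$ is Gaussian with covariance $v_n(t)I$, where $\kappa^2\delta_n^2\le v_n(t)\le C\delta_n^2$. Write $P_n(t,z)$ for its conditional density at $z$. This is a martingale in $n$, it is at most $C\delta_n^{-d}$, and its Lipschitz constant in $z$ is at most $C\delta_n^{-d-1}$. Let
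$$R_n(t)=\int_{B(t,r_n)}\sigma(|s-t|)^{-d}\,d\mu(s),\qquad\|R_n\|=\sup_{t\in\spt\mu}R_n(t).$$
The next proof combines the moment method of local nondeterminism \cite{Be,Pitt,CD} with concentration for a martingale of densities, in the spirit of Shmerkin and Suomala \cite{SS}. It is important that the variance is bounded in terms of the current density $P_n$.

\begin{prop}\label{upper}
Suppose that $\|R_n\|<\infty$. Let $m>n$, $z\in\R^d$ and $u>0$, and let $G:\R^N\to[0,1]$ be a non-random Borel function. With probability at least $1-Ce^{-u}$,
$$\Big|\int G(t)\big(P_m(t,z)-P_n(t,z)\big)d\mu(t)\Big|\le C\Big(u\int R_n(t)P_n(t,z)\,d\mu(t)\Big)^{1/2}+Cu\|R_n\| .$$
\end{prop}

\pf
We claim that, for distinct points $t_1,\ldots,t_p$ in one cube of $\M_n$,
\be
\E\Big[\prod_{k=1}^pP_m(t_k,z)\,\Big|\,\F_n\Big]\le C^{p-1}P_n(t_1,z)\prod_{k=2}^p\sigma\Big(\min_{j<k}|t_k-t_j|\Big)^{-d}.\label{lnd}
\ee
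For $p=1$ this is the martingale property. For $p\ge2$ let $\rho=\min_{j<p}|t_p-t_j|$ and let $l$ be least such that $2r_l\le\rho$. Then $l>n$ and $\sigma(\rho)\le C\delta_l$. If $l\ge m$ then $P_m(t_p,z)\le C\delta_l^{-d}$. If $l<m$, let $Q\in\M_l$ contain $t_p$. Then $\varphi_Q(t_p)=1$ and $\varphi_Q(t_j)=0$ for $j<p$. So only the last factor depends on $\xi_Q$, and its integral with respect to $\xi_Q$ is at most $C\delta_l^{-d}$. In both cases (\ref{lnd}) follows by induction.

For $Q\in\M_n$ put $F_Q=\int_QG(t)P_m(t,z)\,d\mu(t)$. The measure $\mu$ has no atoms. Bound the $k$th factor on the right of (\ref{lnd}) by $\sum_{j<k}\sigma(|t_k-t_j|)^{-d}$ and integrate over $t_p,\ldots,t_1$ in turn. For $p\ge2$ this gives
$$\sum_Q\E[F_Q^p\,|\,\F_n]\le C^p\,p!\,\|R_n\|^{p-2}\int R_n(t)P_n(t,z)\,d\mu(t).$$
Divide $\M_n$ into $4^N$ classes according to the integer coordinates of the cubes modulo $4$. The support of a bump from $\M_l$, $l\ge n$, meets at most one cube of each class, so within a class the $F_Q$ are independent given $\F_n$. Bernstein's inequality \cite[Theorem 2.10]{BLM} states that if $F_j$ are independent and $\sum\E|F_j|^p\le\frac12p!\,va^{p-2}$ for all $p\ge2$, then $|\sum(F_j-\E F_j)|\le\sqrt{2vu}+au$ with probability at least $1-2e^{-u}$. Applying it conditionally to each class completes the proof.
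\qed

We turn to the lower estimate. For the rest of this section we condition on $\G$, so that $\P$ and $\E$ refer only to the signs in (\ref{signrep}). Let $\Hh_n$ be generated by the $\eps_{j,Q}$ with $j<n$; thus $X^n$ is $\Hh_n$-measurable. Let
$$\Lambda_1(x)=\max\{0,1-|x|\}\quad(x\in\R),\qquad\Lambda(x)=\prod_{j=1}^d\Lambda_1(x_j)\quad(x\in\R^d).$$
For a finite measure $\nu$ on $E\times\R^d$ that does not depend on the signs, define its {\it forecast} at $z$ by
$$\langle\nu\rangle_n(z)=\delta_n^{-d}\,\E\Big[\int\Lambda\Big(\frac{X(t)+y-z}{\delta_n}\Big)d\nu(t,y)\,\Big|\,\Hh_n\Big].$$
Here the conditional expectation means integration over the remaining signs. For $Q\in\Cc_n$ let $\nu_Q$ be the restriction of $\nu$ to $E_Q\times\R^d$. Let
$$\Gamma_n(z)=z+\delta_{n+1}\{-b,\ldots,b\}^d\subseteq B(z,\delta_n).$$
The following proposition shows that, whatever has happened so far, a forecast can be moved in either direction by replacing $z$ by a suitable point of $\Gamma_n(z)$.

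\begin{prop}\label{lower}
There is a constant $0<c_0\le\frac12$, depending only on $N$, with the following property. Let $\nu$ be supported by $E\times B(0,\delta_n/10)$, let $z$ be $\Hh_n$-measurable, and put
$$\Delta=\Big(\sum_{Q\in\Cc_n}\frac{\langle\nu_Q\rangle_n(z)^2}{\omega_Q}\Big)^{1/2}.$$
Then
\begin{align}
\E\Big[\min_{z'\in\Gamma_n(z)}\langle\nu\rangle_{n+1}(z')\,\Big|\,\Hh_n\Big]&\le\langle\nu\rangle_n(z)-c_0\Delta,\label{down}\\
\E\Big[\max_{z'\in\Gamma_n(z)}\langle\nu\rangle_{n+1}(z')\,\Big|\,\Hh_n\Big]&\ge\langle\nu\rangle_n(z)+c_0\Delta.\label{up}
\end{align}
\end{prop}

\pf
Fix the signs that generate $\Hh_n$. Let $\chi_1,\chi_2,\chi_3$ be the continuous functions on $\R$ that vanish outside $(-1,1)$, are linear between consecutive points of $\frac12\Z$, and take at $(-\frac12,0,\frac12)$ the values
$$\tfrac16(1,2,-3),\qquad\tfrac16(-1,0,1),\qquad\tfrac16(3,-2,-1)$$
respectively. Then $|\chi_k|\le\Lambda_1$ and $\int\chi_k=0$. Moreover $\chi_1=\Lambda_1/3$ on $I_1=(-\infty,0]$, $\chi_2(x)=x/3$ on $I_2=[-\frac12,\frac12]$, and $\chi_3=-\Lambda_1/3$ on $I_3=[0,\infty)$. Hence
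\be
\chi_k(x')-\chi_k(x)\ge\tfrac13(x'-x)\max\{\Lambda_1(x),\Lambda_1(x')\}\label{mono}
\ee
whenever $x,x'\in I_k$ and $x\le x'\le x+1$. Put $\psi_k(x)=\chi_k(x_1)\prod_{j\ge2}\Lambda_1(x_j)$, and for a bounded Borel function $g$ write
$$\Phi(g)=\delta_n^{-d}\,\E\Big[\int g\Big(\frac{X(t)+y-z}{\delta_n}\Big)d\nu(t,y)\,\Big|\,\Hh_{n+1}\Big].$$

Each function $g=\Lambda\pm\psi_k$ is non-negative, has integral $1$, and is multilinear on the cells of $b^{-1}\Z^d$, as $b$ is even. Therefore $g(x)=\sum_ug(u/b)\Lambda(bx-u)$ and $\sum_ub^{-d}g(u/b)=1$, the sums being over $u\in\{-b,\ldots,b\}^d$. So
$$\Phi(g)=\sum_ub^{-d}g(u/b)\,\langle\nu\rangle_{n+1}(z+\delta_{n+1}u)$$
is an average of the forecasts at the points of $\Gamma_n(z)$. The minimum in (\ref{down}) is thus at most $\Phi(\Lambda)-|\Phi(\psi_k)|$, and the maximum in (\ref{up}) is at least $\Phi(\Lambda)+|\Phi(\psi_k)|$. Since $\E\Phi(\Lambda)=\langle\nu\rangle_n(z)$, it is enough to show that
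$$\Theta:=\max_k\E|\Phi(\psi_k)|\ge c_0\Delta .$$

Let $Q\in\Cc_n$. By (\ref{loc}), as $t\in3Q$, $y\in B(0,\delta_n/10)$ and the remaining signs vary, the first coordinate of $(X(t)+y-z)/\delta_n$ stays in a fixed interval of length $\frac25$. This interval lies in $I_k$ for some $k=k(Q)$. For each $i$, divide $\Cc_n\cap\M_{n+i}$ into $3^{N+1}$ classes according to $k(Q)$ and the integer coordinates of $Q$ modulo $3$.

Consider one class ${\cal K}$, with $k(Q)=k$. Its bumps have disjoint supports, so
$$\Phi(\psi_k)=A+\sum_{Q\in{\cal K}}\eps_{n,Q}D_Q,$$
where $A$ and the $D_Q$ depend only on the signs $\eps_{n,Q'}$ with $Q'\notin{\cal K}$. Changing $\eps_{n,Q}$ from $-1$ to $1$ adds $2\tau_{n,Q}\varphi_Q(t)e_1$ to $(X(t)+y-z)/\delta_n$. By (\ref{mono}) this does not decrease $\psi_k$ for any $(t,y)$. For $t\in E_Q$ it increases $\psi_k$ by at least $\frac23\tau_{n,Q}$ times the larger of the two corresponding values of $\Lambda$. Hence
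$$\E D_Q\ge\tfrac13\tau_{n,Q}\langle\nu_Q\rangle_n(z).$$
By symmetry of the signs, Khintchine's inequality and Jensen's inequality,
$$\Theta\ge\E\Big|\sum_{Q\in{\cal K}}\eps_{n,Q}D_Q\Big|\ge c\,\E\Big(\sum_{Q\in{\cal K}}D_Q^2\Big)^{1/2}\ge c\Big(\sum_{Q\in{\cal K}}\tau_{n,Q}^2\langle\nu_Q\rangle_n(z)^2\Big)^{1/2},$$
with absolute constants. Squaring, multiplying by $4^{-i}$ and summing over all the classes gives $\Delta^2\le C\,3^{N}\Theta^2$.
\qed

Say that $Q\in\Cc_n$ is {\it near} $z$ if $|X^n(t_Q)-z|\le\frac65\delta_n$. This is decided by $\Hh_n$. By (\ref{loc}), for $\nu$ as in Proposition \ref{lower},
\begin{align}
Q\mbox{ near }z\quad&\Longrightarrow\quad|X(t)-z|\le\tfrac32\delta_n\mbox{ for all }t\in3Q,\label{near}\\
Q\mbox{ not near }z\quad&\Longrightarrow\quad z\notin X(Q)\mbox{ and }\langle\nu_Q\rangle_n(z)=0.\label{far}
\end{align}

\section{Covering estimates}

This section is used only for Theorem \ref{bilip}. As in Dvoretzky's random covering problem, see \cite{Kah}, we consider a situation in which the number of small random sets over a typical point is logarithmic, so that a constant factor decides whether every point is covered.

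Let $B$ be Brownian motion on the line, with jointly continuous local time $L_t(z)$. For an interval $I=[s,s+l]$ let $B^I(u)=l^{-1/2}(B(s+lu)-B(s))$, $0\le u\le1$. If $A=A(B)$ is a random compact set determined by $B$ on $[0,1]$, write
$$A^I=B(s)+l^{1/2}A(B^I)$$
for its copy over $I$.

Since $L_1(0)>0$, we may fix $0<a<1$ such that the event $\{L_1>a\mbox{ on }[-a,a]\}$ has probability $p>0$. Let $D=[-a,a]$ on this event and $D=\emptyset$ otherwise. Put $\beta=16/(pa^2)$.

Let $\rho$ be a positive step function on $[0,1]$ with integral $1$ and distribution function $F$. Write $L^\rho$ for the continuous density of the image of $\rho(t)dt$ under $B$. For a large integer $M$, the {\it $(\rho,M)$-children} of $[0,1]$ are the intervals
$$J_j=[t_j,t_j+\eta],\qquad t_j=F^{-1}\Big(\frac{j-\frac12}M\Big),\qquad\eta=\Big(\frac{\beta\log M}M\Big)^2,\qquad1\le j\le M .$$
The children of any other interval are defined by scaling.

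\begin{lem}\label{covered}
If $\rho\equiv1$, then $\P\{D\subseteq\bigcup_jD^{J_j}\}\to1$ as $M\to\infty$.
\end{lem}

\pf
Let $U\subseteq[-a,a]$ be an interval of length $a\sqrt\eta$, and put $s_j=t_j+\eta$. For $2\le j\le M$ let $O_j$ be the time spent in $U$ during $[s_{j-1},s_j]$, and let
$$H_j=\{B(t_j)\in U,\ D^{J_j}\ne\emptyset\}.$$
On $H_j$ we have $U\subseteq D^{J_j}$. Write $\P_j,\E_j$ for conditioning on the path up to time $s_{j-1}$, so that $\P_j(H_j)=p\,\P_j\{B(t_j)\in U\}$. For $u\le v$ the centred normal density of variance $u$ is at most $\sqrt{v/u}$ times that of variance $v$. Using this on $[s_{j-1},t_j]$, and the bound $C\sqrt M$ for the density on $[t_j,s_j]$, we get
$$\E_jO_j\le\frac{2}{pM}\P_j(H_j)+C\eta^{3/2}M^{1/2}.$$
From any starting point, the expected time in $U$ during a period of length $1/M$ is at most $m=C\sqrt{\eta/M}$. The Markov property gives $\E_jO_j^k\le k!\,m^{k-1}\E_jO_j$. Put $\theta=pM/4$. Since $\theta m\to0$, for large $M$ we have
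$$\E_j\big[e^{\theta O_j};H_j^c\big]\le1+2\theta\,\E_jO_j-\P_j(H_j)\le1+C(M\eta)^{3/2}\le1+1/M .$$
By successive conditioning and Markov's inequality,
$$\P\Big\{\mbox{no }H_j\mbox{ occurs and }\sum_jO_j\ge\tfrac12a^2\sqrt\eta\Big\}\le e\cdot e^{-\theta a^2\sqrt\eta/2}=eM^{-2}.$$
Cover $[-a,a]$ by $O(M)$ such intervals $U$. With probability tending to $1$, the local time accumulated outside $[s_1,s_M]$ is at most $a/2$ at every level. If this holds and $D\ne\emptyset$, then $\sum_jO_j\ge\frac12a^2\sqrt\eta$ for every $U$. The lemma follows by summing over $U$.
\qed

\begin{lem}\label{holes}
Let $A\subseteq B([0,1])$ be a random compact set determined by $B$ on $[0,1]$. Let $v,\ell>0$ satisfy $\E\Le(A)\le v$ and $\beta v\ell\le\frac1{100}$. Then, for every $\rho$ and every bounded open interval $U$,
$$\P\Big\{L^\rho<\ell\mbox{ on }U\mbox{ and }U\subseteq\bigcup_jA^{J_j}\Big\}\to0\quad\mbox{as }M\to\infty .$$
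\end{lem}

\pf
Put $u_j=F^{-1}((j-1)/M)$ for $1\le j\le M+1$, and let $\tilde A_j$ be the part of $A^{J_j}$ within distance $M^{-1/3}$ of $B(u_j)$. By H\"older continuity, $\tilde A_j=A^{J_j}$ for all $j$ with probability tending to $1$. Let ${\cal B}$ be generated by all the $B(u_j)$ and $B^{J_j}$. Given ${\cal B}$, the $B(t_j)$ are independent normal variables with variances at least $c/M$, and the $\tilde A_j$ are independent.

Let $q_j(z)=\P\{z\in\tilde A_j\,|\,{\cal B}\}$ and $y_j=\Le(A(B^{J_j}))$. Then $q_j\le C\sqrt{M\eta}\,y_j$. The $y_j$ have Gaussian tails, so with probability tending to $1$ we have $q_j\le\frac12$ everywhere for all $j$. If $U'$ is the middle third of $U$ then, for large $M$,
$$\int_{U'}\sum_jq_j(z)\,dz\le\beta\log M\cdot\frac1M\sum_jy_j{\bf 1}\{B(u_j)\in U\}.$$
The variables $(y_j-\E y_j){\bf 1}\{B(u_j)\in U\}$ are orthogonal with bounded variances. Also the Riemann sums $M^{-1}\sum_j{\bf 1}\{B(u_j)\in U\}$ converge almost surely to $\int_UL^\rho$. Hence, on the event that $L^\rho<\ell$ on $U$, and apart from an event of probability tending to $0$,
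$$\int_{U'}\sum_jq_j(z)\,dz\le2\beta v\ell\,\Le(U)\log M\le\tfrac3{50}\Le(U')\log M .$$
In that case $\sum_jq_j\le\frac18\log M$ on at least half of $U'$, and this set contains $cM^{1/3}$ points at mutual distances greater than $2M^{-1/3}$. Given ${\cal B}$, each of these points lies outside $\bigcup_j\tilde A_j$ with probability $\prod_j(1-q_j)\ge\exp(-2\sum_jq_j)\ge M^{-1/4}$. These events involve disjoint sets of indices $j$, so they are conditionally independent. The conditional probability that none occurs is at most $\exp(-cM^{1/12})$.
\qed

To iterate Lemma \ref{holes} we need a density $\rho$ for which $L^\rho$ is small in weak $L^1$.

\begin{lem}\label{weak}
There is a positive step function $\rho$ with integral $1$ such that $\E\Le\{L^\rho\ge\ell\}\le1/(400\beta\ell)$ for all $\ell>0$.
\end{lem}

\pf
Take $\rho=n^{-1}\sum_{i=0}^{n-1}4^i{\bf 1}_{[0,4^{-i}]}$. The strong Markov property at the hitting time of $z$ gives $\|L_t(z)\|_2\le C\sqrt t\,e^{-z^2/4t}$. Thus
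$$\|L^\rho(z)\|_2\le\frac Cn\sum_{i\ge0}2^i\exp(-4^{i-1}z^2)\le\frac{C_1}{n|z|}$$
with $C_1$ absolute. By Chebyshev's inequality,
$$\E\Le\{L^\rho\ge\ell\}\le\int\min\Big\{1,\Big(\frac{C_1}{n\ell z}\Big)^2\Big\}dz=\frac{4C_1}{n\ell},$$
and we take $n$ large.
\qed

\section{Proofs of main results}

\noindent{\it Proof of Theorem \ref{main}(i).}
Put $n_i=2^i$. Since $w$ is a Dini function, (\ref{rn}) gives $\sum_nw(r_n)<\infty$, and so $\sum_i2^iw(r_{n_i})<\infty$. For a constant $C_2$, the sequence
$$\theta_i=2^{-i}+C_2\sum_{j\ge i}(2/3)^{j-i}\,2^jw(r_{n_j})$$
is therefore summable. If $0<r\le r_{n_j}$ then
$$\sum_{i\le j}\frac{2^i}{\theta_i}\le\sum_{i\le j}\frac{(3/4)^{j-i}}{C_2w(r_{n_j})}\le\frac4{C_2w(r)}.$$
By (\ref{pot}) we may thus choose $C_2$ so that the functions $\gamma_i=2^iR_{n_i}/\theta_i$ satisfy $\sum_i\gamma_i\le1$ on $\spt\mu$. Put $G_i=\sum_{j\ge i}\gamma_j$, and let $L_i(z)$, $a_i(z)$ and $S_i(z)$ be the integrals of $1$, $\gamma_i$ and $G_i$ respectively against the measure $P_{n_i}(t,z)\,d\mu(t)$.

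Take a grid of mesh $4^{-i}\delta_{n_{i+1}}^{d+1}$ in $B(0,i)$; it has at most $\exp(C2^i)$ points. At each of them apply Proposition \ref{upper} with $n=n_i$, $m=n_{i+1}$, with $u$ a large constant multiple of $2^i$, and with $G=1$ and $G=G_{i+1}$. Moving $z$ to a nearest grid point changes each integral involved by $O(4^{-i})$. By the Borel-Cantelli lemma, almost surely, for all large $i$ and all $|z|\le i$,
\begin{align}
|L_{i+1}(z)-L_i(z)|&\le C\sqrt{\theta_ia_i(z)}+C\theta_i,\label{Linc}\\
S_{i+1}(z)&\le S_i(z)-a_i(z)+C\sqrt{\theta_ia_i(z)}+C\theta_i\nonumber\\
&\le S_i(z)-\tfrac12a_i(z)+C\theta_i .\nonumber
\end{align}
Each $S_i$ is bounded and non-negative, so summing the last inequality shows that $\sum_ia_i$ is bounded on bounded sets. By the Cauchy-Schwarz inequality,
$$\sum_{i\ge k}\sqrt{\theta_ia_i(z)}\le\Big(\sum_{i\ge k}\theta_i\Big)^{1/2}\Big(\sum_ia_i(z)\Big)^{1/2}.$$
It follows from (\ref{Linc}) that the continuous functions $L_i$ converge locally uniformly. The measures $L_i(z)dz$ converge weakly to $\mu_X$, because the series for $W$ converges locally uniformly and $v_n\to0$ uniformly. So the limit is a continuous density for $\mu_X$.

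If $E$ carries a measure of finite $K_w$-energy, its normalized restriction to a suitable compact subset satisfies (\ref{pot}). The set where the resulting density is positive is a non-empty open subset of $X(E)$.
\qed

In the next two proofs an exceptional point is found by following the fluctuations from one scale to the next. The idea is akin to that behind Bourgain's theorem on points of finite radial variation \cite{Bou}.

\medskip

\noindent{\it Proof of Theorem \ref{main}(ii).}
Let $\lambda_n$ be the measure on $E\times\R^d$ that places mass $\delta_n^d\omega_Q$ at each point $(t_Q,y)$ with $Q\in\Cc_n$ and $y\in\delta_n\{-2,\ldots,2\}^d$. Define $\beta_n>0$ by
$$\beta_n^{-2}=\lambda_n(E\times\R^d)=5^d\delta_n^d\sum_{Q\in\Cc_n}\omega_Q .$$
By (\ref{cover}) and (\ref{rn}), $\sum_n(N_{r_n}(E)\delta_n^d)^{-1/2}=\infty$. So Lemma \ref{weight}, Markov's inequality and Lemma \ref{div} show that $\sum_n\beta_n=\infty$ almost surely. We condition on $\G$ and assume that this series diverges.

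Let $Z_n(z)$ be the sum of $\omega_Q$ over the cubes $Q\in\Cc_n$ near $z$. It is either $0$ or at least $1$, and by (\ref{far}) it is at least $1$ if $z\in X(E)$. Since $\sum_{u\in\{-2,\ldots,2\}^d}\Lambda(x+u)=1$ for $|x|\le2$, (\ref{near}) gives
\be
\langle\lambda_n\rangle_n(z)\ge Z_n(z).\label{count}
\ee

Fix integers $k\le m$ and a point $z_k\in\R^d$. For $k\le n\le m+1$ let
$$\nu_n=\sum_{j=n}^m\beta_j^3\lambda_j .$$
Given $z_n$, let $z_{n+1}$ be the first point of $\Gamma_n(z_n)$, in lexicographic order, at which $\langle\nu_{n+1}\rangle_{n+1}$ is least. Then $z_n$ is $\Hh_n$-measurable and $|z_n-z_k|\le2\delta_k$. Write
$$S_n=\langle\nu_n\rangle_n(z_n),\qquad T_n=\langle\nu_{n+1}\rangle_n(z_n),\qquad Z_n=Z_n(z_n).$$
By (\ref{count}), $S_n-T_n\ge\beta_n^3Z_n$. The measure $\nu_{n+1}$ is supported by $E\times B(0,\delta_n/10)$, so (\ref{down}) applies to it. In particular $\E[S_{n+1}|\Hh_n]\le S_n$.

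Suppose that $Z_n\ge1$. By (\ref{far}), only the cubes near $z_n$ contribute to $T_n$, so the Cauchy-Schwarz inequality gives $\Delta\ge T_nZ_n^{-1/2}$ in (\ref{down}). Using $c_0Z_n^{-1/2}\le\frac12$ and then $x+y\ge x^{1/3}y^{2/3}$, we obtain
\begin{align*}
S_n-\E[S_{n+1}\,|\,\Hh_n]&\ge(S_n-T_n)+c_0T_nZ_n^{-1/2}\\
&\ge\tfrac12\beta_n^3Z_n+c_0S_nZ_n^{-1/2}\\
&\ge c\,\beta_nS_n^{2/3}.
\end{align*}
The unknown population $Z_n$ has cancelled. By concavity of the cube root we conclude that, in all cases,
$$\E\big[S_{n+1}^{1/3}\,\big|\,\Hh_n\big]\le S_n^{1/3}-c\,\beta_n{\bf 1}\{Z_n\ge1\}.$$
Since $S_k\le\delta_k^{-d}\sum_{n=k}^m\beta_n$, summing gives
$$c\sum_{n=k}^m\beta_n\,\P\{Z_n\ge1\}\le\Big(\delta_k^{-d}\sum_{n=k}^m\beta_n\Big)^{1/3}.$$
If $B(z_k,2\delta_k)\subseteq X(E)$ then $Z_n\ge1$ for all $k\le n\le m$. Therefore
$$\P\big\{B(z_k,2\delta_k)\subseteq X(E)\big\}\le C\delta_k^{-d/3}\Big(\sum_{n=k}^m\beta_n\Big)^{-2/3},$$
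which tends to $0$ as $m\to\infty$. Taking all $k$ and all rational $z_k$ shows that, almost surely, the compact set $X(E)$ contains no ball.
\qed

\noindent{\it Proof of Theorem \ref{main}(iii).}
Let $E=\spt\mu$. For $Q\in\Cc_n\cap\M_{n+i}$ and $t\in E_Q$ put
$$g_Q=2^{-i}\delta_n^{-d}\mu(3Q),\qquad\beta_n(t)=(g_Q/\omega_Q)^{1/2}.$$
Let $t\in E$ satisfy (\ref{wolff}), so that $\sum_n(\delta_n^{-d}\mu(B(t,r_n)))^{1/2}=\infty$. By Lemma \ref{weight} applied to $\{t\}$, for each $l$ we have $\omega_{Q_n(t)}\le4^l$ with probability at least $1-C4^{-l}$. In that case $i\le l$ and
$$\beta_n(t)\ge8^{-l/2}\big(\delta_n^{-d}\mu(B(t,r_{n+l}))\big)^{1/2}.$$
By Lemma \ref{div}, $\sum_n\beta_n(t)=\infty$ almost surely. We condition on $\G$. By the theorems of Fubini and Egorov, we may assume that this series diverges uniformly on a Borel set $F\subseteq E$ with $\mu(F)>0$.

Fix $M>0$ and let $\Omega_M$ be the event that $\mu_X\le M\Le$. We must show that $\P(\Omega_M)=0$. Put $\theta=c_0(2\cdot3^N5^dM)^{-1/2}$. Fix $k$ and, for $n\ge k$, let
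$$G_n={\bf 1}_F\prod_{k\le j<n}(1+\theta\beta_j)^{-1},$$
so that $\|G_n\|_\infty\to0$. Regard $\nu_n=G_n\mu$ as a measure on $E\times\{0\}$. We have $\sum_{z\in\delta_k\Z^d}\delta_k^d\langle\nu_k\rangle_k(z)=\mu(F)$, and $X(E)$ lies in a bounded set that does not depend on the signs. So there is an $\Hh_k$-measurable $z_k$ with $\langle\nu_k\rangle_k(z_k)\ge c_1$, where $c_1>0$ depends neither on $k$ nor on the signs. Let $z_{n+1}$ be the first point of $\Gamma_n(z_n)$ at which $\langle\nu_{n+1}\rangle_{n+1}$ is greatest, and put $S_n=\langle\nu_n\rangle_n(z_n)$. Define the stopping time
$$T=\inf\big\{n\ge k:\mu\{t:|X^n(t)-z_n|\le2\delta_n\}>5^dM\delta_n^d\big\}.$$
By (\ref{small}), $T=\infty$ on $\Omega_M$.

Suppose that $n<T$. By (\ref{near}), (\ref{small}) and the bounded overlap of the cubes $3Q$ of each size, the sum of $g_Q$ over the cubes near $z_n$ is at most $2\cdot3^N5^dM$. Apply (\ref{up}) to $\nu=\nu_{n+1}$. By (\ref{far}) and the Cauchy-Schwarz inequality,
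$$\E[S_{n+1}\,|\,\Hh_n]\ge\sum_{Q\in\Cc_n}\big(1+\theta(g_Q/\omega_Q)^{1/2}\big)\langle\nu_Q\rangle_n(z_n)=S_n .$$
Also, only points $t$ with $|X^n(t)-z_n|\le2\delta_n$ contribute to $S_n$ or $S_{n+1}$, so
$$S_n\le5^dM\|G_n\|_\infty,\qquad S_{n+1}\le(5b)^dM .$$
Thus on $\{T>k\}$ the process $S_{n\wedge T}$ is a submartingale bounded by $(5b)^dM$, and it tends to $0$ if $T=\infty$. It follows that, whether or not $T>k$,
$$\P(\Omega_M^c\,|\,\Hh_k)\ge\P(T<\infty\,|\,\Hh_k)\ge\min\Big\{1,\frac{c_1}{(5b)^dM}\Big\}.$$
The right side does not depend on $k$. By L\'evy's zero-one law the left side tends to the indicator of $\Omega_M^c$ as $k\to\infty$. Hence $\P(\Omega_M)=0$.
\qed

\noindent{\it Proof of Theorem \ref{dich}.}
Write $u(r)=(h(r)/\sigma(r)^d)^{1/2}$. If $J<\infty$ then $u$ is non-decreasing near $0$. Let $w(r)=u(2r)$ for small $r$, extended as a constant. This is a Dini function, and
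\be
\int K_w(|s-t|)\,d\mu(s)\le C+\sum_{k\ge k_0}\mu(B(t,2^{-k}))K_w(2^{-k-1})\le C+C\sum_{k\ge k_0}u(2^{-k})\label{gauge}
\ee
for a suitable $k_0$ and all $t\in E$. The last sum is finite, so $\mu_X$ has a continuous density by Theorem \ref{main}(i). The set $X(E)=\spt\mu_X$ is the closure of the open set on which this density is positive.

If $J=\infty$ then (\ref{cover}) holds, since $N_r(E)\le C/h(r)$. Also (\ref{wolff}) holds for the normalized restriction of $\mu$ to any open rational cube that meets $E$. By continuity, any open set meeting $X(E)$ contains the image of such a cube. So (ii) follows from parts (ii) and (iii) of Theorem \ref{main}.
\qed

\noindent{\it Proof of Corollary \ref{fbm}.}
(i) If ${\cal H}^h(E)>0$ then by Frostman's lemma $E$ supports a measure with $\mu(B(t,r))\le Ch(r)$, and (\ref{pot}) follows as in (\ref{gauge}). So both statements follow from Theorem \ref{main}(i).

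(ii) Put $w_k=w(2^{-k})$ and $u_k=w_k/(w_0+\cdots+w_k)$. Then $u_k$ decreases, $u_k\le Cw_k$ and $u_{k+1}/u_k\to1$. As $\sum w_k=\infty$, the Abel-Dini theorem gives
$$\sum u_k=\infty,\qquad\sum u_k^2/w_k<\infty .$$
Since $0<\alpha d<N$, there are integers $m_k$ with $m_0=0$, $0\le m_{k+1}-m_k\le N$ and $2^{-m_k}\asymp2^{-k\alpha d}u_k^2$. Starting from $[0,1]^N$, retain $2^{m_{k+1}-m_k}$ of the closed dyadic children of each retained cube of side $2^{-k}$. The natural measure $\mu$ on the limit set $E$ satisfies $\mu(B(t,2^{-k}))\asymp2^{-k\alpha d}u_k^2$ for $t\in E$. Hence ${\cal H}^h(E)>0$ and $\mu$ has finite $K_w$-energy, while $X(E)$ is almost surely nowhere dense by Theorem \ref{dich}(ii). Finally $\sum u_k^2<\infty$, so
$$\E\int|\widehat{\mu_X}(\lambda)|^2d\lambda\le C\iint|s-t|^{-\alpha d}d\mu(s)d\mu(t)<\infty .$$
Thus almost surely $\mu_X$ is absolutely continuous and $\Le(X(E))>0$.
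\qed

\noindent{\it Proof of Corollary \ref{lt}.}
Apply Theorem \ref{dich} to Lebesgue measure on $[0,1]^N$. Only joint continuity needs comment. In the proof of Theorem \ref{main}(i), apply Proposition \ref{upper} also to the functions $G={\bf 1}_{[0,u]}$, with $u$ in a grid in $[0,1]^N$ of the same mesh as that used for $z$. There are at most $\exp(C2^i)$ of these, and $\int_{[0,u]}P_n(t,z)\,dt$ has Lipschitz constant at most $C\delta_n^{-d-1}$ in $(z,u)$. So (\ref{Linc}) holds for these integrals uniformly in $u$, and they converge locally uniformly in $(z,u)$.
\qed

\noindent{\it Proof of Theorem \ref{bilip}.}
Take $\rho$ from Lemma \ref{weak}. Put $\ell_k=2^k/(400\beta)$ and
$$A_0=B([0,1]),\qquad A_k=\{z:L^\rho(z)\ge\ell_k\}\quad(k\ge1).$$
Then $\E\Le(A_k)\le2^{1-k}$ for all $k\ge0$, since $\E\Le(A_0)=\sqrt{8/\pi}$. So Lemma \ref{holes} applies with $A=A_{k-1}$ and $\ell=\ell_k$. Almost surely $A_k$ is empty for large $k$.

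We construct two families of intervals $I_m$ and $I'_m$, $m=1,2,\ldots$, numbered generation by generation and from left to right, starting from $I_1=I'_1=[0,1]$. At step $m$ we choose an integer $M_m\ge2$, and add the $(1,M_m)$-children of $I_m$ to the first family and the $(\rho,M_m)$-children of $I'_m$ to the second. We also choose integers $k_g$ and positive numbers $\epsilon_m$, with $\epsilon_1=1$, as follows.

When all the intervals of generation $g$ have been formed, and before any of them is subdivided, choose $k_g\ge1$, larger than the earlier values, so that with probability at least $1-2^{-g}$
\begin{itemize}
\item[(a)] $A_{k_g}^{I'_m}=\emptyset$ for every $m$ in generation $g$.
\end{itemize}
At a step $m$ in generation $g$, choose $M_m$ large and then $\epsilon_{m+1}<\epsilon_m/2$ small, so that with probability at least $1-2^{-m}$ both of the following hold:
\begin{itemize}
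\item[(b)] $D^{I_m}$ is covered by the sets $D^J$, where $J$ runs over the children of $I_m$;
\item[(c)] for $1\le k\le k_g$, every interval of length $\epsilon_m$ disjoint from $A_k^{I'_m}$ contains an interval of length $\epsilon_{m+1}$ that is disjoint from $A_{k-1}^J$ for every child $J$ of $I'_m$.
\end{itemize}
Property (b) comes from Lemma \ref{covered} and scaling. For (c), rescale $I'_m$ to $[0,1]$, and let $\epsilon$ be the rescaled value of $\epsilon_m$. Every interval of length $\epsilon$ contains an open mesh interval of length $\epsilon/3$. With probability as near $1$ as we wish, the range of the path meets only mesh intervals from a fixed finite family. Apply Lemma \ref{holes} to each of these and each $k\le k_g$ to choose $M_m$. The uncovered parts are open, so $\epsilon_{m+1}$ can then be chosen.

Let $E$ and $E'$ be the limit sets of the two families. The intervals $I_m$ and $I'_m$ have the same length. Provided that $M_m$ is large, the gaps left in them by their children all have lengths comparable to $\Le(I_m)/M_m$, with constants depending only on $\rho$. Consider the increasing piecewise linear homeomorphism of $[0,1]$ that matches the intervals of generation $g$, and all the gaps formed so far, in the two families. Its slopes lie in a fixed interval $[1/C,C]$. As $g\to\infty$ these maps converge to a bi-Lipschitz homeomorphism $\Psi$ with $\Psi(E)=E'$.

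By the Borel-Cantelli lemma, almost surely (a), (b) and (c) hold from some generation onwards. Within a generation the events $\{D^{I_m}\ne\emptyset\}$ are independent and have probability $p$, so almost surely some of them occur in arbitrarily late generations. By (b), each point of such an interval $D^{I_m}$ lies in $D^J$ for some $J$ in every later generation, and so lies within $a\Le(J)^{1/2}$ of $B(J)$. By continuity and compactness, $D^{I_m}\subseteq B(E)$.

Now let $U$ be any open interval. Take $g$ so large that (a), (b) and (c) hold from generation $g$ onwards and that $\epsilon_m<\Le(U)$ for the first $m$ in generation $g$. Start with a subinterval of $U$ of length $\epsilon_m$. By (a) it is disjoint from $A_{k_g}^J$ for every interval $J$ of generation $g$ in the second family. Apply (c) with $k=k_g$ at each step of generation $g$ in turn. This produces a subinterval disjoint from $A_{k_g-1}^J$ for every $J$ of generation $g+1$. Continue through the following generations, lowering $k$ by one in each. After $k_g$ generations we have a subinterval of $U$ disjoint from $A_0^J=B(J)$ for every $J$ of generation $g+k_g$, and hence from $B(E')$. So $B(E')$ is nowhere dense.
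\qed

\section{Further remarks}

We end with some comments and some questions that remain open.

\begin{itemize}
\item[1.] The proof of Theorem \ref{main}(i) needs only a summable sequence $\theta_i$ with $\sum_i2^iR_{2^i}/\theta_i$ bounded on $\spt\mu$. So the Dudley-type condition $\sum_i(2^i\|R_{2^i}\|)^{1/2}<\infty$ is sufficient for a continuous density. By analogy with \cite{Bar} we expect it to be necessary for $h$-regular measures even when $h/\sigma^d$ is not monotonic, but we have not proved this.

\item[2.] The integral in (\ref{wolff}) is a Wolff potential in the sense of nonlinear potential theory \cite{HW}, with exponent $p=3$, whereas square integrable densities correspond to $p=2$. We do not know an exact condition for an arbitrary measure $\mu$ to have an image with continuous density.

\item[3.] The field $Y$ is held fixed throughout the proof of Theorem \ref{main}(i). That result therefore remains true if any continuous non-random drift is added to $X$; compare \cite{EH}.

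\item[4.] The distinction between covering almost all points and covering all points has a discrete counterpart in the percolation of words studied by Benjamini and Kesten \cite{BK}. The cube root argument may be of use for randomly labelled trees and for other critical random constructions.

\item[5.] Condition {\bf (S2)} is used only in Lemma \ref{split}. It would be interesting to replace it by the strong local nondeterminism assumed in \cite{FX}. Our results also do not cover the Brownian sheet, or nearly differentiable processes for which $\alpha_2=1$ in (\ref{scaling}).
\end{itemize}

\end{document}
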